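\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Dfn}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[Thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\ce}{\mathcal E}
\newcommand{\cf}{\mathcal F}
\newcommand{\cs}{\mathcal S}
\newcommand{\ct}{\mathcal T}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cdim}{Cdim}

\begin{document}

\title[Resistance metrics and conformal dimension]{Resistance metrics, spectral triples\\ and the conformal dimension of fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 28A80, 30L10; Secondary 31C25, 58B34}
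\keywords{conformal dimension, spectral dimension, resistance metric, spectral triple}

\begin{abstract}
A compact metric space can be deformed quasisymmetrically so that distance measures the effective $p$-resistance in all its nets if and only if it is linearly connected and its Ahlfors regular conformal dimension $q$ is less than $p$. The infimum of the dimensions of these deformations is $q(p-1)/(p-q)$, and their energies are generalized residues of discrete spectral triples. No self-similarity or symmetry is assumed. If such a space is uniformly branched and $q<2$, then every number in $(q,2)$, and none outside $[q,2)$, is the spectral dimension of a sub-Gaussian diffusion on an Ahlfors regular deformation. In particular, the conformal dimension is the infimum of the spectral dimensions.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

This paper determines which compact metric spaces acquire, after a quasisymmetric deformation, an energy that can be read off the lengths of the edges of their approximating graphs. It also determines, up to one endpoint, the dimensions that these deformations can have.

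The starting point is the work of Guido and Isola \cite{GI}, which follows \cite{CGIS}. They associate with a nested fractal a Dirac operator $D$ that reverses each edge and divides by its length, and they recover the Hausdorff dimension and measure, the geodesic distance and the self-similar energy. The energy is a residue of $\Tr(|[D,f]|^2|D|^{-s})$, so it is determined by the metric. For the Vicsek set they obtain all the self-similar energies by deforming the square into a rhombus. This suggests two questions. Which fractals have a deformation whose geometry produces an energy? How far can the spectral dimension of that energy be moved?

The first question meets a basic difficulty of analysis on fractals. Constructions of energies rest on finite ramification \cite{Li,Ba}, or on symmetries which make the resistance between points comparable with the resistance across annuli \cite{BB,KZ,CQ1,MS}. Kigami \cite{Ki23} isolated the required comparison under the name of $p$-conductive homogeneity. Assuming it, he constructed $p$-energies for $p$ larger than the Ahlfors regular conformal dimension $\Cdim X$. The assumption can fail even for carpet-like self-similar sets \cite{CQ2,CC}. For the second question, the known general fact is the inequality of Kigami \cite[Section 4.7]{Ki20}, proved for resistance forms by Sasaya \cite{Sa}: a spectral dimension $d_s<2$ satisfies $\Cdim X\le d_s$.

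We prove a converse to this inequality. Call a metric \emph{$p$-ohmic} if its nets, regarded as networks of wires, have effective resistances governed by distance, both between points and across annuli (Definition \ref{d:ohmic}). This is a version of conductive homogeneity for nets. Theorem \ref{t:main} states that $X$ is quasisymmetric to a $p$-ohmic space exactly when $X$ is linearly connected and $\Cdim X<p$. Let $\cs(X)$ be the set of spectral dimensions of sub-Gaussian diffusions on Ahlfors regular deformations of $X$, with the Hausdorff measure as reference measure. Theorem \ref{t:spec} states that $\cs(X)$ meets $(1,2)$ exactly when $X$ is linearly connected, uniformly branched and of conformal dimension less than $2$, and that in this case
\begin{equation}\label{e:intro}
(\Cdim X,\,2)\ \subset\ \cs(X)\ \subset\ [\Cdim X,\,2).
\end{equation}

The closest earlier results that we know concern trees, where a geodesic metric is already a resistance metric. Bonk and Meyer showed that quasiconformal trees have geodesic deformations of dimension close to $1$ \cite{BM1}, and studied uniform branching in \cite{BM2}. Quasisymmetric changes of metric for a \emph{given} Dirichlet form are the subject of \cite{Ki12,KM}; here the form has to be found. In \cite{Mu2} the exponents are prescribed and a space is built to fit them; here the space is given. A non-canonical diffusion on the Sierpi\'nski carpet is constructed in \cite{CQW}. To our knowledge, the first inclusion in \eqref{e:intro} is new even for that carpet.

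In Section 2 we state the main theorem and prove that its conditions are necessary.

Section 3 contains the construction. We multiply the conductances of a fine graph by one weight for each scale, from fine to coarse. Since $\Cdim X<p$, the weights can be large everywhere while cutoff functions at the next scale remain cheap. We then add highly conducting wires, which meet only through well separated links. A link has just two terminals, so its conductance can be tuned to be exactly $1$. This prevents the constants from growing with the number of scales, and replaces symmetry. The use of one weight per scale is familiar from constructions of measures and metrics \cite{VK,KL,CP}. The wires are laid in boundedly many rounds of distant modifications, a device borrowed from \cite{Tu,Ma}.

In Section 4 we apply the spectral triple of \cite{GI} to ohmic metrics; the passage to the limit follows \cite{KZ,Ki23}. In Section 5 we prove \eqref{e:intro}.

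\section{Preliminaries}

\subsection{Metric spaces and conformal dimension}

Throughout, $(X,d)$ is a compact metric space with at least two points, balls are open, and $1<p<\infty$. An \emph{$\eps$-net} is a maximal set $Y$ with mutual distances at least $\eps$. It is a graph, with $x\sim y$ when $0<d(x,y)\le3\eps$. A \emph{cutoff for $U$ in $U'$} is a function with values in $[0,1]$ which is $1$ on $U$ and $0$ outside $U'$.

The \emph{Assouad dimension} is the infimum of the $\alpha$ for which every ball of radius $r$ is covered by $C\kappa^{-\alpha}$ balls of radius $\kappa r$, for all $\kappa\in(0,1)$. The space is \emph{doubling} if this dimension is finite. It is \emph{$\alpha$-regular} if it carries a measure with $\mu(B(x,r))\asymp r^\alpha$ for $r\le\diam X$; such a measure is comparable with the Hausdorff measure $H^\alpha$.

A metric $\varrho$ is \emph{quasisymmetric} to $d$ if $\varrho(x,y)/\varrho(x,z)\le\Phi\big(d(x,y)/d(x,z)\big)$ for some homeomorphism $\Phi$ of $[0,\infty)$. These metrics form the \emph{gauge} of $X$. The \emph{conformal dimension} $\Cdim X$ is the infimum of the $\alpha$ such that the gauge contains an $\alpha$-regular metric, with $\inf\emptyset=\infty$.

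\begin{Dfn}
$X$ is \emph{linearly connected} if any $x,y$ lie in a continuum of diameter at most $Cd(x,y)$. A \emph{tripod of size $t$} consists of three continua with a common point, each containing a point at distance at least $t$ from the other two. A connected space is \emph{uniformly branched} if, for some $c>0$, every ball of radius $r\le\diam X$ contains a tripod of size $cr$.
\end{Dfn}

By the distortion estimates of \cite[Chapter 10]{He}, doubling, linear connectedness and uniform branching depend only on the gauge. An arc is a \emph{$\lambda$-quasi-arc} if its subarc between any two points $u,v$ has diameter at most $\lambda d(u,v)$.

\begin{Thm}\label{t:cited}
Let $X$ be doubling and linearly connected.
\begin{enumerate}
\item[(i)] There is $\lambda\ge1$ such that any two points are joined by a $\lambda$-quasi-arc.
\item[(ii)] Let $s>0$. Suppose that, on every $\kappa r$-net, there is a cutoff $\psi$ for $B(x,r)$ in $B(x,2r)$ with $\sum_{u\sim v}|\psi(u)-\psi(v)|^s=o(1)$ as $\kappa\to0$, uniformly in $x$, $r$ and the net. Then $\Cdim X\le s$.
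\end{enumerate}
\end{Thm}
\begin{proof}
For (i) see \cite{Tu,Ma}. Statement (ii) is one half of the description of $\Cdim X$ as a critical exponent in \cite{CP} and \cite[Section 4.6]{Ki20}.
\end{proof}

Projecting a quasi-arc to nearest points of a net gives the following fact.
\begin{enumerate}
\item[(P)] Two points of an $\eps$-net at distance at most $t\eps$, $t\ge1$, are joined by a path of diameter at most $Ct\eps$. If $X$ is $Q$-regular, it can be chosen with at most $Ct^Q$ edges.
\end{enumerate}

\begin{Lemma}\label{l:porous}
Let $X$ be uniformly branched and $\lambda\ge1$. There is $c_1>0$ such that, for each $\lambda$-quasi-arc $J$, every ball of radius $r\le\diam X$ contains a ball of radius $c_1r$ disjoint from $J$.
\end{Lemma}
\begin{proof}
Suppose that every point of $B(x,r/2)$ is within $\eps$ of $J$; it suffices to show $\eps\gtrsim r$. Take a tripod $A_1,A_2,A_3$ of size $cr/2$ in this ball, with distinguished points $x_i\in A_i$, and take $y_i\in J$ within $\eps$ of $x_i$. We may assume that $y_2$ lies between $y_1$ and $y_3$. Following $A_1\cup A_3$ we find a sequence in $J$ from $y_1$ to $y_3$, with steps at most $3\eps$, staying within $\eps$ of $A_1\cup A_3$. The point $y_2$ lies between two consecutive terms. Hence $cr/2\le d(x_2,A_1\cup A_3)\le(3\lambda+2)\eps$.
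\end{proof}

\subsection{Energies and ohmic metrics}

For an $\eps$-net $Y$ and $U\subset X$, set
$$
E_Y(f;U)=\eps^{1-p}\sum_{x\in Y\cap U}\ \sum_{y\sim x}|f(x)-f(y)|^p,\qquad E_Y(f)=E_Y(f;X).
$$

\begin{Dfn}\label{d:ohmic}
A doubling metric $\varrho$ is \emph{$p$-ohmic} if there is $C$ such that, for all $0<\eps\le r$ and every $\eps$-net $Y$,
\begin{enumerate}
\item[(O1)] $|f(x)-f(y)|^p\le Cr^{p-1}E_Y(f;B(x,Cr))$ for all $f$ and all $x,y\in Y$ with $\varrho(x,y)\le r$;
\item[(O2)] for each $x\in X$ there is a cutoff $\psi$ on $Y$ for $B(x,r)$ in $B(x,2r)$ with $E_Y(\psi)\le Cr^{1-p}$.
\end{enumerate}
\end{Dfn}

By an \emph{energy} we mean a measure-valued map $f\mapsto\Gamma(f)$ of one of two kinds. The first is $\Gamma(f)(U)=\sum_{u\in U}\sum_{v\sim u}W(u)|f(u)-f(v)|^p$, with $W>0$, on a finite graph with vertices in $X$. Functions on the vertices are extended to $X$ through a nearest point map when needed. The second, for $p=2$, is the energy measure of a strongly local regular Dirichlet form \cite{FOT}.

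If cutoffs $\psi_y$, $y\in Y$, satisfy $\sum\psi_y\ge1$, the \emph{interpolation} of $g:Y\to\mathbb R$ is $\tilde g=\sum g(y)\psi_y/\sum\psi_y$. The identity
$(\tilde g(u)-\tilde g(v))\sum_y\psi_y(u)=\sum_y(g(y)-\tilde g(v))(\psi_y(u)-\psi_y(v))$ gives
\begin{equation}\label{e:interp}
|\tilde g(u)-\tilde g(v)|\le\osc\{g(y):\psi_y(u)+\psi_y(v)>0\}\ \sum_y|\psi_y(u)-\psi_y(v)|.
\end{equation}
For Dirichlet forms, the chain rule gives the corresponding bound on $\Gamma(\tilde g)$. We also use that the energy of a maximum of functions is at most the sum of their energies.

\begin{Lemma}\label{l:transfer}
Let $\varrho$ be doubling. Suppose that for each $\eps>0$ there is an energy $\Gamma$, with edges shorter than $\eps/2$ in the graph case, such that for all $r\ge\eps$ and $x\in X$
\begin{enumerate}
\item[(E1)] $|f(x)-f(y)|^p\le Cr^{p-1}\Gamma(f)(B(x,Cr))$ whenever $\varrho(x,y)\le r$;
\item[(E2)] there is a cutoff $\psi$ for $B(x,r)$ in $B(x,3r/2)$ with $\Gamma(\psi)(X)\le Cr^{1-p}$.
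\end{enumerate}
If $C$ does not depend on $\eps$, then $\varrho$ is $p$-ohmic.
\end{Lemma}
\begin{proof}
Let $Y$ be an $\eps$-net. Summing (E1) with $r=3\eps$ gives $E_Y(f)\lesssim\Gamma(f)(X)$, so (E2) implies (O2). Given $g$ on $Y$, interpolate it with the cutoffs for the balls $B(y,\eps)$. Only $y$ and its neighbours contribute to $\Gamma(\tilde g)$ on $B(y,\eps)$. Hence \eqref{e:interp} gives $\Gamma(\tilde g)(B(y,\eps))\lesssim E_Y(g;\{y\})$. Also $|\tilde g(y)-g(y)|^p\le\eps^{p-1}E_Y(g;\{y\})$. Now (E1) for $\tilde g$ gives (O1) for $g$.
\end{proof}

The \emph{resistance distance} of $\Gamma$ is
$$
\varrho_\Gamma(x,y)=\sup\{|f(x)-f(y)|^p:\Gamma(f)(X)\le1\}^{1/(p-1)}.
$$
We recall why it satisfies the triangle inequality. Only functions with $f(x)\le f(y)\le f(z)$ need attention. For these, $f\wedge f(y)$ and $f\vee f(y)$ have energies $e_1,e_2$ with $e_1+e_2\le1$, and H\"older's inequality gives
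$$
f(z)-f(x)\le\varrho_\Gamma(x,y)^{1-1/p}e_1^{1/p}+\varrho_\Gamma(y,z)^{1-1/p}e_2^{1/p}\le(\varrho_\Gamma(x,y)+\varrho_\Gamma(y,z))^{1-1/p}.
$$

\subsection{Heat kernels}

Let $X$ be $\alpha$-regular, $\mu=H^\alpha$ and $\beta>1$. A strongly local regular Dirichlet form $(\ce,\cf)$ on $L^2(\mu)$ satisfies $\mathrm{HK}(\alpha,\beta)$ if it has a heat kernel such that, for all $t>0$ and almost all $x,y$,
\begin{align*}
p_t(x,y)&\le C(t\wedge1)^{-\alpha/\beta}\exp\Big(-c\big(d(x,y)^\beta/t\big)^{1/(\beta-1)}\Big),\\
p_t(x,y)&\ge c\,(t\wedge1)^{-\alpha/\beta}\qquad\text{if }d(x,y)\le ct^{1/\beta}.
\end{align*}
Its \emph{spectral dimension} is $2\alpha/\beta$.

\begin{Thm}\label{t:hk}
$\mathrm{HK}(\alpha,\beta)$ holds if and only if there are $C,r_0>0$ with the following properties, where $B=B(x,r)$, $CB=B(x,Cr)$, and $f\in\cf$ is arbitrary and taken quasi-continuous.
\begin{enumerate}
\item[(PI)] For every ball, $\inf_{a\in\mathbb R}\int_B(f-a)^2d\mu\le Cr^\beta\,\Gamma(f)(CB)$.
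\item[(CS)] For $r<r_0$ there is a cutoff $\psi\in\cf$ for $B$ in $CB$, independent of $f$, such that $\int f^2d\Gamma(\psi)\le C\,\Gamma(f)(CB)+Cr^{-\beta}\int_{CB}f^2d\mu$.
\end{enumerate}
\end{Thm}
\begin{proof}
See \cite[Theorem 1.2]{GHL}. For bounded spaces and this form of (CS), see \cite{Mu1}, in particular Lemma 6.2.
\end{proof}

\section{Ohmic metrics in a conformal gauge}

\begin{Thm}\label{t:main}
Let $X$ be a compact metric space with at least two points, $1<p<\infty$ and $q=\Cdim X$.
\begin{enumerate}
\item[(i)] The gauge of $X$ contains a $p$-ohmic metric if and only if $X$ is linearly connected and $q<p$.
\end{enumerate}
Assume that this is the case, and set $\alpha_p=q(p-1)/(p-q)$.
\begin{enumerate}
\item[(ii)] The infimum of the Assouad dimensions of the $p$-ohmic metrics in the gauge is $\alpha_p$.
\item[(iii)] If $X$ is uniformly branched, the gauge contains an $\alpha$-regular $p$-ohmic metric for every $\alpha>\alpha_p$. Otherwise it contains no such metric with $\alpha>1$.
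\end{enumerate}
\end{Thm}

We begin with the necessary conditions. The dimension bound below is Kigami's inequality in the present setting.

\begin{Prop}\label{p:nec}
Let $(X,\varrho)$ be $p$-ohmic, of Assouad dimension $\alpha$. Then $X$ is linearly connected and $\Cdim X\le\alpha p/(\alpha+p-1)$. If $\varrho$ is $\alpha$-regular and $\alpha>1$, then $X$ is uniformly branched.
\end{Prop}
\begin{proof}
Let $\eps<r=\varrho(x,y)$, and let $Y$ be an $\eps$-net containing $x,y$. Let $f$ be the indicator of the set of vertices that can be reached from $x$ inside $B(x,(C+3)r)$. Then $E_Y(f;B(x,Cr))=0$, so $f(y)=1$ by (O1). A Hausdorff limit of the resulting paths, as $\eps\to0$, is a continuum of diameter $\lesssim r$ containing $x,y$.

Let $\alpha'>\alpha$ and $s<p$. On a $\kappa r$-net, the cutoff in (O2) varies along $O(\kappa^{-\alpha'})$ edges. By H\"older's inequality,
$$
\sum_{u\sim v}|\psi(u)-\psi(v)|^s\lesssim\kappa^{(p-1)s/p-\alpha'(1-s/p)}.
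$$
The exponent is positive when $s>\alpha'p/(\alpha'+p-1)$, and Theorem \ref{t:cited}(ii) applies.

For the last statement, fix $B(x,r)$ with $r\le\diam X$. Let $J$ be a $\lambda$-quasi-arc from $x$, stopped when it first reaches distance $r/4$. Choose $z\in J$ with $\varrho(x,z)=r/8$, and set $r'=r/(16\lambda)$. The point $z$ divides $J$ into two arcs, and each endpoint of $J$ is at distance at least $2r'$ from the opposite arc. If some point of $B(z,r')$ is at distance at least $\eps$ from $J$, then a quasi-arc from $z$ to that point completes a tripod of size $\eps\wedge r'$ in $B(x,r)$. It therefore suffices to prove that $\eps\gtrsim r$ whenever all of $B(z,r')$ is within $\eps$ of $J$.

Assume $\eps/r$ is small, and let $Y$ be an $\eps$-net. For $y\in Y'=Y\cap B(z,r')$ choose $b(y)\in J$ within $\eps$ of $y$. Using the order of $J$, set
$$
g(y)=\#\{y'\in Y':b(y')\le b(y)\}.
$$
By the quasi-arc property, $g$ changes by $O(1)$ along each edge in $Y'$. It takes each value $O(1)$ times. Let $r''=r'/(2C+4)$, with $C$ as in (O1). The ball $B(z,r'')$ contains $\gtrsim(r/\eps)^\alpha$ points of $Y$, so the values of $g$ at two of them differ by $\gtrsim(r/\eps)^\alpha$. For these two points (O1) involves only edges in $Y'$, and gives
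$$
(r/\eps)^{\alpha p}\lesssim(r/\eps)^{p-1+\alpha}.
$$
Since $(\alpha-1)(p-1)>0$, this bounds $r/\eps$.
\end{proof}

\section{On the construction of ohmic metrics}

In this section $X$ is linearly connected, $\Cdim X<p$ and $\alpha>\alpha_p$. We choose $d$ in the gauge so that it has diameter $1$ and is $Q$-regular, with $Q<p$ and $Q(p-1)/(p-Q)<\alpha$. We can then fix exponents with
\begin{equation}\label{e:exp}
a=\frac{\alpha}{p-1},\qquad 0<\tau_0<\frac Qa<\tau<p-Q.
\end{equation}
For a small $\delta>0$, to be chosen last, let $r_n=\delta^n$. Let $V_0\subset V_1\subset\cdots$ be $r_n$-nets, with nearest point maps $\pi_n$. A constant is called \emph{structural} if it depends only on $(X,d)$ and $p$.

\subsection{Circuits}

Fix $n$, write $V=V_n$ and $Z=V_{n+1}$, and rescale $d$ so that $r_n=1$. Let $d_Z$ be the graph distance on $Z$, so that $d\le3\delta\,d_Z$.

For each pair of neighbours in $V$ choose a $\lambda$-quasi-arc joining them, and let $J$ be the union of these arcs. Boundedly many of them meet any unit ball. If $X$ is uniformly branched, repeated use of Lemma \ref{l:porous} gives a structural $c\in(0,1/2]$ and points $o_x$ such that
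\begin{equation}\label{e:free}
B(o_x,4c)\subset B(x,1)\setminus J,\qquad x\in V.
\end{equation}
Otherwise we put $c=1/2$.

\begin{Dfn}
An \emph{$m$-circuit} consists of connected sets $S_x\subset Z$ with $x\in S_x$, one for each $x\in V$, called \emph{nodes}, and of paths in $Z$, called \emph{links}, such that
\begin{enumerate}
\item distinct nodes are at $d_Z$-distance at least $m$;
\item each link has $m$ edges and joins two distinct nodes;
\item each link is at $d_Z$-distance at least $m$ from all the other nodes and links.
\end{enumerate}
Nodes and links are called \emph{pieces}. The \emph{root} of $S_x$ is $x$, and the roots of a link are those of its two nodes. The \emph{star} of $x$ is the union of the pieces having $x$ as a root.
\end{Dfn}

By (1) and (2), links are geodesics. Let $1\le t\le m$. Keep a subpath of $t$ edges in each link, and add the two remaining parts to the respective nodes. This produces a $t$-circuit with the same union and the same linked pairs, and no star increases. We call this operation \emph{shrinking}.

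\begin{Lemma}\label{l:circuit}
There are structural constants $R\ge1$ and $c'>0$ such that, for small $\delta$, there is an $m$-circuit with $c'/\delta\le m\le c/(4\delta)$ and the following properties. It lies within $d$-distance $c$ of $J$. The star of each $x$ is contained in $B(x,R)$. Two nodes share at most one link. The nodes of any two neighbours in $V$ are connected through at most $R$ links.
\end{Lemma}
\begin{proof}
Project each chosen quasi-arc to a path $\eta$ in $Z$, within distance $\delta$ of it. Colour these paths with a structural number of colours, so that paths of equal colour are at $d$-distance more than $10$. Start with $S_x=\{x\}$, no links, and $m=m_0=\lfloor c/(4\delta)\rfloor$. We treat the colours in turn. Distances in the rest of the proof refer to $d_Z$ unless stated otherwise.

For a path $\eta$ of the current colour, let $V_\eta$ be the set of roots whose stars come within distance $m_0$ of $\eta$ when we start on this colour. We shall only add points within distance $m_0$ of such an $\eta$, and only to stars with root in $V_\eta$. Thus, while this colour is treated, any piece within distance $m_0$ of $\eta$ has all its roots in $V_\eta$.

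We describe one round, which turns an $m$-circuit into a $t$-circuit with $t=\lfloor m/6\rfloor$. It acts simultaneously on all paths of the colour. Let $\eta$ run from $x$ to $y$, and let $I_\eta$ be the set of roots connected to $x$ through links with both roots in $V_\eta$. If $y\in I_\eta$, nothing is added for $\eta$.

Otherwise, divide the pieces within distance $m$ of $\eta$ into those with all roots in $I_\eta$ and those with no root in $I_\eta$. Their unions $\Sigma'\ni x$ and $\Sigma''\ni y$ are at distance at least $m$. Let $v$ be the first point of $\eta$ at distance $t$ from $\Sigma''$, and $u$ the last point before $v$ at distance $t$ from $\Sigma'$. The subpath $\eta[u,v]$ is at distance at least $t$ from the whole circuit. Mark points $u'\in\Sigma'$ and $v'\in\Sigma''$ at distance $t$ from $u$ and $v$ respectively.

A marked point is at distance less than $m/2$ from at most one node and at most one link. If both exist, they are incident. Conversely, a link is that close to at most one marked point. Indeed, a link close to $u'$ is one of the pieces of $\Sigma'$, and so is far from $v'$; and marked points of different paths are far apart. If a link is that close to a marked point, one of its two nodes is at distance at least $m/2$ from the point. Shrink the link to the $t$ edges next to that node. Shrink the other links arbitrarily. Now each marked point lies in a node, and is at distance at least $m/2-t\ge2t$ from every other piece.

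Add $\eta[u,v]$ and a geodesic from $u'$ to $u$ to the node containing $u'$. Add a geodesic from $v$ to $v'$ as a new link. Each geodesic stays within distance $t$ of its marked point. It is therefore at distance at least $t$ from all the previous pieces, except the node containing that point. Additions for different paths are far apart. So we have a $t$-circuit, and $I_\eta$ has grown.

After $\max_\eta\#V_\eta$ rounds the ends of every $\eta$ are connected through at most $\#V_\eta$ links. Treating one colour increases the $d$-radius of the stars by at most $3\lambda+2$. Hence the radii of the stars, the numbers $\#V_\eta$ and the total number of rounds have structural bounds. All added points are within $d$-distance $3\delta m_0+\delta\le c$ of $J$. Finally we discard repeated links.
\end{proof}

\subsection{Weights}

Return to the original scale and fix $N$. For functions on $V_N$, let $\Gamma_N$ be the graph energy with $W=1$, and let $\mu_N$ be the counting measure of $V_N$. Given positive functions $w_n$ on $X$, define downwards
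$$
\Gamma_n=w_n\Gamma_{n+1},\qquad\mu_n=w_n^{-a}\mu_{n+1},\qquad0\le n<N.
$$

\begin{Prop}\label{p:weights}
There are $A,C_0,\delta,\Lambda$, independent of $N$, and $\Lambda/r_n$-Lipschitz functions $w_n:X\to[\delta^{-\tau_0},\Lambda]$, such that for $0\le n\le N$ and $x\in V_n$:
\begin{enumerate}
\item[$(a_n)$] $|f(x)-f(y)|^p\le C_0\,\Gamma_n(f)(B(x,Ar_n))$ for all $f$ and all neighbours $y$ of $x$ in $V_n$;
\item[$(b_n)$] there is a cutoff $\psi$ for $B(x,r_n)$ in $B(x,Ar_n)$ with $\Gamma_n(\psi)(X)\le C_0$;
\item[$(c_n)$] if $X$ is uniformly branched, then $1\le\mu_n(B(x,r_n))\le C_0$.
\end{enumerate}
If $X$ is not uniformly branched, then $w_n\ge\delta^{-\tau}$.
\end{Prop}
\begin{proof}
Let $K$ be a structural bound for $\#(V_n\cap B(x,(R+3)r_n))$, and set
$$
A=2R^2+3R+5,\qquad C_0=(3R)^p+3^pRK.
$$
The statements at level $N$ are immediate, with $\psi$ the indicator of $x$. Assume them at all levels larger than $n$. Rescale so that $r_n=1$, and take the circuit of Lemma \ref{l:circuit}. Extend $d_Z$ to $X$ through $\pi_{n+1}$. By (P), points at distance $O(\delta)$ have $d_Z$-distance $O(1)$. The estimates written with $O$, $o$ and $\lesssim$ refer to $\delta\to0$. They may depend on $A$, $C_0$ and the exponents, but are uniform in $n$ and $N$.

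\smallskip
\emph{Step 1: the background weight.} If $X$ is not uniformly branched, set $w^\circ=\delta^{-\tau}$. Otherwise set
$$
\theta_x=\Big(1-\frac{d(\cdot,o_x)}c\Big)_+,\qquad
w^\circ=\Big(\delta^{a\tau}+\sum_{x\in V}\frac{\theta_x}{\int\theta_x\,d\mu_{n+1}}\Big)^{-1/a}.
$$
By $Q$-regularity and $(c_{n+1})$ we have $\int\theta_x\,d\mu_{n+1}\asymp\delta^{-Q}$. So in both cases \eqref{e:exp} gives $\delta^{-\tau_0}\le w^\circ\le\delta^{-\tau}$ for small $\delta$. Let $\Gamma^\circ=w^\circ\Gamma_{n+1}$. We claim:
\begin{enumerate}
\item[$(*)$] If $F,F'\subset V_N$ and $d_Z(F,F')\ge m/20$, there is $\phi:V_N\to[0,1]$, equal to $1$ on $F$ and $0$ on $F'$, such that $\Gamma^\circ(\phi)(B)=o(1)$ for balls $B$ of bounded radius.
\end{enumerate}
Indeed, let $g$ be the function $2-60\,d_Z(\cdot,F)/m$ on $Z$, truncated to $[0,1]$. Let $\phi$ be its interpolation by the cutoffs $\psi_z$ of $(b_{n+1})$. It has the required values. Since $m\asymp1/\delta$, \eqref{e:interp} gives $\Gamma^\circ(\phi)\lesssim\delta^p\sum_z\Gamma^\circ(\psi_z)$. Hence $\Gamma^\circ(\phi)(B)\lesssim\delta^{p-Q-\tau}=o(1)$.

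\smallskip
\emph{Step 2: a scale at which functions are nearly constant.} The lower bounds on the weights give
\begin{equation}\label{e:mono}
\Gamma^\circ\ge\delta^{-\tau_0(i-n)}\,\Gamma_i,\qquad n<i\le N.
\end{equation}
Fix an integer $j_0\ge pQ/\tau_0$. Set $j=\min(N,n+j_0)$ and $\zeta=\delta^{j-n}$. Then, for $u,v\in V_N$,
\begin{equation}\label{e:small}
|f(u)-f(v)|\le o(1)\,\Gamma^\circ(f)(B(u,1))^{1/p}\qquad\text{if }d(u,v)\le(A+4)\zeta.
\end{equation}
To see this, join $\pi_ju$ to $\pi_jv$ by $O(1)$ edges of $V_j$. For $j\le i<N$, join $\pi_iu$ to $\pi_{i+1}u$ by $O(\delta^{-Q})$ edges of $V_{i+1}$, and do the same for $v$. By (P) these paths lie within $O(\delta)$ of $u$. Apply $(a_i)$ and \eqref{e:mono} to each edge, at its own level. The first path contributes a factor $O(\delta^{\tau_0/p})$. The others occur only if $j=n+j_0$, and together contribute $O(\delta^{-Q+\tau_0(j_0+1)/p})=O(\delta^{\tau_0/p})$. Note that $\Lambda$ plays no part in this estimate.

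\smallskip
\emph{Step 3: the wires.} For each piece $S$ of the circuit, replace its edges by paths in $V_j$ of diameter $O(\delta)$. This gives a connected set $S^*\subset V_j$ containing $S$, with $O(\zeta^{-Q})$ points. Let
$$
b_S=1\wedge\big(A+1-d(\cdot,S^*)/\zeta\big)_+,\qquad M=\zeta^{-pQ}/\delta.
$$
We have $b_S=1$ on $B(u,A\zeta)$ for $u\in S^*$. Summing $(a_j)$ along a simple path in $S^*$ therefore gives
\begin{equation}\label{e:wire}
|f(u)-f(v)|^p\le o(1)\,M\int b_S\,d\Gamma^\circ(f),\qquad u,v\in S^*.
\end{equation}
With numbers $t_T\in[0,M]$ to be chosen, one for each link $T$, define
$$
w_n=w^\circ\Big(1+M\sum_{x\in V}b_{S_x}+\sum_Tt_Tb_T\Big).
$$
Let $P_x=\{u\in V_N:d(u,S_x^*)\le(A+4)\zeta\}$. Edges of $V_N$ have length at most $3\zeta$, so $P_x$ contains both ends of every edge on which $b_{S_x}$ does not vanish. For small $\delta$, \eqref{e:small} and \eqref{e:wire} yield
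\begin{equation}\label{e:pin}
|f(u)-f(x)|^p\le\Gamma_n(f)(B(x,R+2)),\qquad u\in P_x.
\end{equation}

\smallskip
\emph{Step 4: tuning the links.} Let $T$ be a link with roots $x,y$, and let $U_T=\{u:d_Z(u,T)\le m/3\}$. Set
$$
k_T(t)=\min\Big\{\int_{U_T}(1+tb_T)\,d\Gamma^\circ(h):\ h:V_N\to[0,1],\ h|_{P_x}=1,\ h|_{P_y}=0\Big\}.
$$
This function is continuous in $t$ and symmetric in $x,y$. By $(*)$ we have $k_T(0)<1$. Since $T^*$ meets both $P_x$ and $P_y$, \eqref{e:wire} gives $k_T(M)>1$. Choose $t_T$ with $k_T(t_T)=1$. This completes the definition of $w_n$.

\smallskip
\emph{Step 5: proof of $(a_n)$.} Let $x,y$ be the roots of a link $T$, and put $e^p=\Gamma_n(f)(B(x,3R+2))$. Suppose that $\Delta=f(x)-f(y)-2e>0$. By \eqref{e:pin}, the truncation of $(f-f(y)-e)/\Delta$ to $[0,1]$ is a competitor for $k_T(t_T)$. Hence $1\le e^p/\Delta^p$. It follows that $|f(x)-f(y)|\le3e$ in all cases. Adding along at most $R$ links gives $(a_n)$, with the constant $(3R)^p$.

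\smallskip
\emph{Step 6: proof of $(b_n)$.} Fix $x\in V$ and let $I=V\cap B(x,R+3)$. Let $\ct$ be the set of links with exactly one root in $I$. Linked roots are less than $2R$ apart, so $\#\ct$ has a structural bound; we take $K$ large enough at the outset that $\#\ct\le RK$. Pieces with a root in $I$ lie in $B(x,2R+3)$, and pieces with a root outside $I$ avoid $B(x,3)$.

By $(*)$ there is a function $\phi$ with $\Gamma^\circ(\phi)(X)=o(1)$ such that
\begin{itemize}
\item $\phi=1$ on $B(x,1)$ and within $d_Z$-distance $m/10$ of the pieces with all roots in $I$;
\item $\phi=0$ outside $B(x,2R+4)$ and within $d_Z$-distance $m/10$ of the pieces with no root in $I$.
\end{itemize}
For $T\in\ct$, $(*)$ also gives $\chi_T$ with $\Gamma^\circ(\chi_T)(X)=o(1)$, equal to $1$ within $d_Z$-distance $m/10$ of $T$ and to $0$ beyond $d_Z$-distance $m/5$. Let $h_T$ be a minimizer for $k_T(t_T)$, with the value $1$ on the side of $I$. Define
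$$
\psi=\phi+\sum_{T\in\ct}\chi_T(h_T-\phi).
$$
The supports of the $\chi_T$ are far apart, and $\psi$ is a cutoff for $B(x,1)$ in $B(x,2R+4)$. It is constant on each $P_y$, because there either $\chi_T=0$ or $h_T=\phi$. It is constant near each link not in $\ct$, and equals $h_T$ near $T\in\ct$. Consequently
$$
\Gamma_n(\psi)(X)=\Gamma^\circ(\psi)(X)+\sum_{T\in\ct}t_T\int b_T\,d\Gamma^\circ(h_T).
$$
Write $\partial f=f(u)-f(v)$ for an edge $(u,v)$ of $V_N$. If all the $\chi_T$ vanish on the edge, then $\partial\psi=\partial\phi$. Otherwise just one of them does not, we have $u\in U_T$, and $|\partial\psi|\le|\partial\phi|+|\partial\chi_T|+|\partial h_T|$. Therefore
$$
\Gamma_n(\psi)(X)\le3^{p-1}\sum_{T\in\ct}k_T(t_T)+o(1)\le3^{p-1}RK+o(1)\le C_0.
$$

\smallskip
\emph{Step 7: proof of $(c_n)$.} By \eqref{e:free}, all the $b_S$ vanish on the support of $\theta_x$. So $w_n=w^\circ$ there, and $\mu_n(B(x,1))\ge1$. Since $w_n\ge w^\circ$ everywhere,
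$$
\mu_n(B(x,1))\le\#(V\cap B(x,2))+O(\delta^{a\tau-Q})\le C_0.
$$

None of the conditions imposed on $\delta$ involves $n$, $N$ or $\Lambda$. Fix such a $\delta$, with $(A+2)\delta\le1$. Since $\zeta\ge\delta^{j_0}$, the formula for $w_n$ bounds its supremum and its Lipschitz constant by a number $\Lambda$ independent of $n$ and $N$.
\end{proof}

\subsection{Conclusion}

From now on constants may depend on $\delta$ and $\Lambda$.

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:nec}, it remains to construct a $p$-ohmic metric in the gauge with Assouad dimension at most $\alpha$, which is $\alpha$-regular if $X$ is uniformly branched.

For fixed $N$, set $W_n=w_0\cdots w_{n-1}$ and $\ell_n=W_n^{-1/(p-1)}$, so that $\Gamma_0=\ell_n^{1-p}\Gamma_n$ and $\mu_0=\ell_n^\alpha\mu_n$. The function $\log W_n$ has Lipschitz constant at most $\sum_{i<n}\Lambda/r_i\le\Lambda/r_n$. Thus, for each fixed $t$ and some $0<\lambda_1\le\lambda_2<1$,
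\begin{equation}\label{e:ell}
\ell_n\asymp\ell_n(u)\ \text{ on }B(u,tr_n),\qquad\lambda_1\ell_n\le\ell_{n+1}\le\lambda_2\ell_n.
\end{equation}
Apply $(a_i)$, $i\ge n$, along paths through the points $\pi_iu$ and $\pi_iv$, as in Step 2, and sum the geometric series. For $u,v\in V_N$ with $d(u,v)\le r_n$ we get
\begin{equation}\label{e:two}
|f(u)-f(v)|^p\lesssim\ell_n(u)^{p-1}\,\Gamma_0(f)(B(u,Cr_n)).
\end{equation}
For $u\in X$, the maximum of the cutoffs of $(b_n)$ over $x\in V_n\cap B(u,2r_n)$ is a cutoff $\psi$ for $B(u,r_n)$ in $B(u,(A+2)r_n)$ with
\begin{equation}\label{e:cap}
\Gamma_0(\psi)(X)\lesssim\ell_n(u)^{1-p}.
\end{equation}
Let $\varrho_N$ be the resistance distance of $\Gamma_0$ on $V_N$. By \eqref{e:two} at level $n$ and \eqref{e:cap} at level $n+2\le N$, we have $\varrho_N(u,v)\asymp\ell_n(u)$ when $r_{n+1}<d(u,v)\le r_n$.

Let $N\to\infty$ along a subsequence such that each $w_n$ converges uniformly and $\varrho_N$ converges on all pairs in $\bigcup_nV_n$. We keep the notation $\ell_n$ for the limits, which satisfy \eqref{e:ell}. The limit distance extends by uniform continuity to a metric $\varrho$ on $X$, with
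\begin{equation}\label{e:rho}
\varrho(u,v)\asymp\ell_n(u)\qquad\text{if }r_{n+1}<d(u,v)\le r_n.
\end{equation}
By \eqref{e:ell} and \eqref{e:rho}, $\varrho$ is quasisymmetric to $d$, hence doubling. Moreover there is $k$ with the following property: if $r\le\diam_\varrho X$ and $n$ is the first index with $\ell_n(u)\le r$, then $\ell_n(u)\asymp r$ and
\begin{equation}\label{e:balls}
B(u,\delta^kr_n)\subset B_\varrho(u,r)\subset B(u,\delta^{-k}r_n).
\end{equation}

Fix $\eps>0$. Balls of $\varrho$-radius $\gtrsim\eps$ involve only finitely many levels $n$. For a large $N$ in the subsequence, the functions $\ell_n$ at these levels are within a factor $2$ of their limits, and the edges of $V_N$ are as short as we wish. Then \eqref{e:two} gives (E1) for $\Gamma_0$ and $\varrho$ at all scales $r\ge\eps$. To obtain (E2), cover $B_\varrho(u,r)$ by boundedly many $\varrho$-balls whose radius is a small fixed multiple of $r$, and take the maximum of the corresponding cutoffs \eqref{e:cap}. The constants do not depend on $\eps$. By Lemma \ref{l:transfer}, $\varrho$ is $p$-ohmic.

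If $X$ is uniformly branched, $(c_n)$, $(c_{n+1})$ and \eqref{e:ell} give $\mu_0(B(u,r_n))\asymp\ell_n(u)^\alpha$ for all $u\in X$ and $n<N$. Any weak limit point of the measures $\mu_0$ satisfies the same estimate for all $n$. By \eqref{e:balls}, $\varrho$ is $\alpha$-regular.

Otherwise $w_n\ge\delta^{-\tau}$. With $n$ as in \eqref{e:balls}, the ball $B_\varrho(u,r)$ is covered by $O(\delta^{-Qi})$ balls of $d$-radius $r_{n+i}$. Each has $\varrho$-diameter $O(r\delta^{\tau i/(p-1)})$. So the Assouad dimension of $\varrho$ is at most $Q(p-1)/\tau<\alpha$.
\end{proof}

\section{A residue formula for the energy of an ohmic space}

Let $(X,\varrho)$ be $p$-ohmic with diameter $1$. Choose $2^{-n}$-nets $Y_1\subset Y_2\subset\cdots$, and let $E$ be the disjoint union of their sets of oriented edges. For $e=(e^+,e^-)\in E$, write $\ell(e)=\varrho(e^+,e^-)$ and $\partial f(e)=f(e^+)-f(e^-)$. As in \cite{GI}, a function $f$ acts on $\ell^2(E)$ by multiplication by $f(e^+)$, and $D$ reverses each edge and divides by its length. With the algebra of Lipschitz functions this is a spectral triple. For $f\in C(X)$ set
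$$
Z_f(s)=\Tr\big(|[D,f]|^p|D|^{-s}\big)=\sum_{e\in E}\ell(e)^{s-p}|\partial f(e)|^p.
$$
Fix a free ultrafilter $\omega$ on $\mathbb N$, and put $\Res^\omega_{s_0}Z=\lim_{k\to\omega}k^{-1}Z(s_0+1/k)$.

\begin{Thm}\label{t:triple}
Let $\ce(f)=\Res^\omega_1Z_f$ and $\cf=\{f\in C(X):\ce(f)<\infty\}$.
\begin{enumerate}
\item[(i)] The Connes distance $d_D(x,y)=\sup\{|f(x)-f(y)|:\|[D,f]\|\le1\}$ is comparable with $\varrho$.
\item[(ii)] $\ce(f)\asymp\sup_nE_{Y_n}(f)$, and $Z_f$ has abscissa of convergence $1$ for non-constant $f\in\cf$. The space $\cf$ is a dense subalgebra of $C(X)$, complete for $\|\cdot\|_\infty+\ce^{1/p}$. The measures given by $\int g\,d\Gamma(f)=\Res^\omega_1\Tr(g|[D,f]|^p|D|^{-s})$ satisfy {\rm(E1)} and {\rm(E2)} at all scales.
\item[(iii)] If $\varrho$ is $\alpha$-regular, then $\Tr|D|^{-s}$ has abscissa of convergence $\alpha$, and the functional $g\mapsto\Res^\omega_\alpha\Tr(g|D|^{-s})$ is a measure comparable with $H^\alpha$. If also $p=2$, then $(\ce,\cf)$ is a strongly local regular Dirichlet form on $L^2(H^\alpha)$ satisfying $\mathrm{HK}(\alpha,\alpha+1)$.
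\end{enumerate}
\end{Thm}
\begin{proof}
(i) We have $\|[D,f]\|=\sup_e|\partial f(e)|/\ell(e)$, so $d_D\ge\varrho$. The points nearest to $x$ in $Y_i$ and $Y_{i+1}$ are equal or adjacent in $Y_{i+1}$. If $\varrho(x,y)\le2^{-n}$, the points of $Y_n$ nearest to $x$ and $y$ are equal or adjacent; for $n=1$ this holds for all $x,y$. Summing over $i\ge n$ gives $d_D\lesssim\varrho$.

(ii) Summing (O1) over the edges of $Y_n$ gives
\begin{equation}\label{e:wm}
E_{Y_n}(f)\lesssim E_{Y_k}(f),\qquad k\ge n.
\end{equation}
Also $Z_f(s)\asymp\sum_n2^{-n(s-1)}E_{Y_n}(f)$, locally uniformly in $s$. The first two assertions follow. The comparison with $\sup_nE_{Y_n}$ shows that $\cf$ is an algebra and is complete.

For $x,y\in\bigcup_nY_n$, (O1) holds on $Y_k$ for all large $k$. Taking the residue gives (E1) with a larger constant, and it extends to all $x,y$ by continuity. By (O2) and a covering, there are cutoffs $\psi_k$ on $Y_k$ for $B(x,r)$ in $B(x,4r/3)$ with $E_{Y_k}(\psi_k)\lesssim r^{1-p}$, for large $k$. They are uniformly H\"older by (O1). So a subsequence converges on $\bigcup_nY_n$ to a function with a continuous extension $\psi$. By \eqref{e:wm}, $\ce(\psi)\lesssim r^{1-p}$. This proves (E2). In particular $\cf$ separates points, so it is dense.

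(iii) A ball of radius $r\ge2^{2-n}$, $r\le1$, contains $\asymp(2^nr)^\alpha$ points of $Y_n$, each with at least one and boundedly many neighbours. This gives the abscissa, and shows that the residue measure of the ball is $\asymp r^\alpha$.

Let $p=2$. By (E1), $\|f\|_\infty\lesssim\|f\|_2+\ce(f)^{1/2}$, so the form is closed and regular by (ii). It is Markovian term by term. It is strongly local because finitely many edges do not affect the residue. The identity
$$
\partial f\,\partial(fg)-\tfrac12\partial(f^2)\,\partial g=\tfrac12\big(g(e^+)+g(e^-)\big)(\partial f)^2
$$
shows that $\Gamma$ is its energy measure. Integrating (E1) gives (PI) with $\beta=\alpha+1$. For $\psi$ as in (E2) and $B=B(x,2r)$, (E1) gives
$$
\int f^2d\Gamma(\psi)\lesssim r^{-1}\sup_Bf^2\lesssim\Gamma(f)(CB)+r^{-1-\alpha}\int_Bf^2dH^\alpha,
$$
which is (CS). Theorem \ref{t:hk} completes the proof.
\end{proof}

\begin{rem}
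For nested fractals, \cite{GI} obtains ordinary residues and recovers the measure up to a constant factor. In the present generality we use generalized residues, and recover distance and measure up to bounded factors.
\end{rem}

\section{On the conformal dimension as an infimum of spectral dimensions}

Let $\cs(X)$ be the set of numbers $2\alpha/\beta$ such that some $\alpha$-regular metric in the gauge of $X$ carries a form satisfying $\mathrm{HK}(\alpha,\beta)$.

\begin{Thm}\label{t:spec}
The set $\cs(X)$ meets $(1,2)$ if and only if $X$ is linearly connected, uniformly branched, and $\Cdim X<2$. In this case
$$
(\Cdim X,\,2)\subset\cs(X)\subset[\Cdim X,\,2),
$$
and in particular $\Cdim X=\inf\cs(X)$.
\end{Thm}

\begin{Lemma}\label{l:conv}
Let $(X,d)$ carry a form satisfying $\mathrm{HK}(\alpha,\beta)$, and let $s=2\alpha/\beta$. If $s<2$, the gauge contains an $s/(2-s)$-regular $2$-ohmic metric. If $s\ge2$, then $\Cdim X\ge2$.
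\end{Lemma}
\begin{proof}
By (CS) with $f=1$ and a covering, each $B(x,r)$ has a cutoff in $B(x,(1+t)r)$ with energy at most $C_tr^{\alpha-\beta}$, for any fixed $t>0$.

Suppose $\beta>\alpha$. Summing (PI) over balls of dyadically decreasing radii shows that the elements of $\cf$ are continuous, with $|f(x)-f(y)|^2\lesssim r^{\beta-\alpha}\Gamma(f)(B(x,Cr))$ for $d(x,y)\le r$. So the resistance distance satisfies $\varrho_\Gamma\asymp d^{\beta-\alpha}$. It is in the gauge, is regular of dimension $\alpha/(\beta-\alpha)=s/(2-s)$, and satisfies (E1) and (E2). Lemma \ref{l:transfer} applies.

Suppose $\beta\le\alpha$, so that the cutoffs have bounded energy. Assume that the gauge contains a $Q$-regular metric $d'$ with $Q<2$. By quasisymmetry and a covering, each $B_{d'}(y,\eps)$ has a cutoff in $B_{d'}(y,3\eps/2)$ of bounded energy. Use these to interpolate a non-constant $d'$-Lipschitz function $g$ from an $\eps$-net for $d'$. The interpolations converge uniformly to $g$ and have energy $O(\eps^{2-Q})\to0$. This contradicts (PI) for a ball containing $X$.
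\end{proof}

\begin{proof}[Proof of Theorem \ref{t:spec}]
Let $s\in\cs(X)$ with $s<2$. By Lemma \ref{l:conv} and Proposition \ref{p:nec}, $X$ is linearly connected and $\Cdim X\le s$; if $s>1$, it is also uniformly branched. This proves the necessity of the conditions. Together with the second part of Lemma \ref{l:conv}, it proves the second inclusion.

Assume the conditions, and note that $\Cdim X\ge1$ since $X$ is connected. If $\Cdim X<s<2$, then $\alpha=s/(2-s)>\alpha_2$. Theorem \ref{t:main}(iii) gives an $\alpha$-regular $2$-ohmic metric in the gauge. Theorem \ref{t:triple}(iii) then gives a form with spectral dimension $2\alpha/(\alpha+1)=s$.
\end{proof}

\begin{Cor}
Let $X\subset\mathbb R^n$ be a linearly connected self-similar set with the open set condition and Hausdorff dimension less than $2$. If $X$ contains a homeomorphic copy of the letter Y, then $(\Cdim X,2)\subset\cs(X)\subset[\Cdim X,2)$.
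\end{Cor}
\begin{proof}
The set is Ahlfors regular, so $\Cdim X<2$. Each ball contains a similar copy of $X$ of comparable size, hence a tripod of comparable size.
\end{proof}

\begin{rem}
The Corollary covers the Sierpi\'nski carpet and its linearly connected variants without symmetry. The Sierpi\'nski gasket has conformal dimension $1$ \cite{TW}, so every spectral dimension in $(1,2)$ occurs in its gauge. The forms obtained are not claimed to be self-similar. We do not decide when the endpoint $\Cdim X$ belongs to $\cs(X)$. Nor do we describe $\cs(X)$ when $\Cdim X\ge2$, although Theorem \ref{t:main} and Theorem \ref{t:triple}(ii) still provide $p$-energies on linearly connected spaces for every $p>\Cdim X$.
\end{rem}

\end{document}
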